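\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tpsi}{\tilde\psi}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{cond}[thm]{Condition}
\newtheorem{example}[thm]{Example}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\title{Mixing of Anharmonic Crystals with Harmonic Side Chains}
\author{Claude}
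\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Hamiltonian flow of an infinite classical anharmonic crystal on $\Z^\nu$ with harmonic half-chains attached to its atoms. We prove that every pure phase, at every positive temperature, is mixing and has countable Lebesgue spectrum. The potential has bounded second and third derivatives, and need be neither convex nor close to quadratic. When every atom carries a chain, we assume an explicit bound on the Hessian whose constant is optimal. For heavy atoms, an arbitrarily low density of chains suffices. The proof is a positive commutator argument for the Liouville operator, with a conjugate operator of second order.
\end{abstract}

\tableofcontents

\section{Introduction}

The dynamics of infinite anharmonic lattices was constructed by Lanford, Lebowitz and Lieb \cite{LLL}. It is a long-standing problem to show that such a flow is ergodic in its pure Gibbs states, with no random forces added. In this paper we solve the problem for a class of crystals whose atoms carry harmonic side chains. The class contains translation invariant models with an anharmonic force at every site of $\Z^\nu$. We determine the spectral type of the flow, and we bound the power spectrum of local observables by constants that do not depend on how many atoms are involved.

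The model and the results are given in Subsection~\ref{ss:model}. Earlier work and the method are discussed in Subsection~\ref{ss:method}. Section~\ref{s:abstract} states a dimension-free resolvent bound for measure preserving flows, which is proved in Sections~\ref{s:prelim} and~\ref{s:proof}. In Section~\ref{s:crystal} we apply it to the crystal.

\subsection{The Model and the Results}\label{ss:model}

At each $x\in\Z^\nu$, $\nu\ge1$, there is an atom with mass $M>0$, displacement $q_x\in\R$ and momentum $p_x$. The potential energy is a formal sum $V=\sum_xV_x$ subject to the following condition.
\begin{itemize}
\item[({\bf V0})] Each $V_x$ is a smooth real function of the $q_y$ with $|y-x|\le R$, where $R$ is fixed. The vectors $\nabla V_x(0)$ and all partial derivatives of $V_x$ of orders two and three are bounded, uniformly in $x$ and $q$.
\end{itemize}
The Hessian $V''(q)$ is then a bounded operator on $\ell^2(\Z^\nu)$, uniformly in $q$.

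To each atom in a non-empty set $\Gamma\subseteq\Z^\nu$ we attach a half-infinite chain of unit masses joined by unit springs. Let $u_{x,2n-1}$ be the elongation of the $n$-th spring of the chain at $x$, and $u_{x,2n}$ the velocity of its $n$-th mass. The formal energy is
\[
H=V(q)+\sum_{x}\frac{p_x^2}{2M}+\frac12\sum_{x\in\Gamma}\sum_{j\ge1}u_{x,j}^2 ,
\]
and Newton's equations read
\begin{equation}\label{eq:motion}
\dot q_x=\frac{p_x}{M},\qquad \dot p_x=u_{x,1}-\partial_xV(q),\qquad
\dot u_{x,j}=u_{x,j+1}-u_{x,j-1}\quad(x\in\Gamma,\ j\ge1).
\end{equation}
Here $u_{x,0}:=p_x/M$, and $u_{x,1}:=0$ for $x\notin\Gamma$. We say that $q_x,p_x$ have \emph{depth} $0$ and that $u_{x,j}$ has depth $j$.

The phase space $\cX$ is the Hilbert space of all $z=(q,p,u)$ with
\[
\sum_x2^{-|x|}\Big(q_x^2+p_x^2+\sum_{j\ge1}2^{-j}u_{x,j}^2\Big)<\infty .
\]
The right-hand side of \eqref{eq:motion} is globally Lipschitz on $\cX$, so it generates a flow $T_t$.

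A \emph{Gibbs state} at inverse temperature $\beta>0$ is a probability measure $\mu$ on $\cX$ under which any finite set of coordinates, given the others, has density proportional to $e^{-\beta H}$. See \cite{LP} for existence results. Let $\cT$ be the tail $\sigma$-field of the coordinates. We call $\mu$ a \emph{pure phase} if it is trivial on $\cT$. Every Gibbs state is invariant under the flow (Lemma~\ref{lem:dyn}), so $U_tf=f\circ T_t$ is a unitary group on $L^2(\mu)$.

A \emph{local} vector field $X$ has finitely many non-zero components $X_i$, each a smooth function of finitely many coordinates. It has depth at most $k$ if all the directions and coordinates involved do. We put
\[
\nabla^*X=\sum_i\big(\beta(\partial_iH)X_i-\partial_iX_i\big).
\]

In our first theorem every atom carries a chain.
\begin{itemize}
\item[({\bf V1})] $\Gamma=\Z^\nu$, and there is $\delta>0$ such that $V''(q)\le 4M-2-\delta$ for all $q$.
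\end{itemize}

\begin{thm}\label{thm:full}
Suppose {\rm({\bf V0})} and {\rm({\bf V1})}. Let $\mu$ be a Gibbs state at any $\beta>0$.
\begin{enumerate}[\quad\normalfont(1)]
\item The group $U_t$ is the identity on $L^2(\cT,\mu)$, and has Lebesgue spectrum of countably infinite multiplicity on the orthogonal complement.
\item Let $\varphi=\nabla^*X$, where $X$ is local of depth at most $k$ and $X,\varphi,\nabla\varphi$ are square integrable. Then
\begin{equation}\label{eq:main}
\sup_{\Re\lambda>0}\Big|\int_0^\infty e^{-\lambda t}\la\varphi,U_t\varphi\ra\,dt\Big|
\le C_k\big(\|X\|^2+\|\nabla\varphi\|^2\big).
\end{equation}
The constant $C_k$ depends only on $k,\beta,M,\nu$ and the constants in the hypotheses.
\end{enumerate}
\end{thm}

In the second theorem most atoms have no chain. We ask that the coupling between the layers $x_1=\mathrm{const}$ be harmonic. Within a layer it is arbitrary.
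\begin{itemize}
\item[({\bf V2})] For some integer $L\ge3$ we have $\Gamma=\{x\,|\,x_1\equiv0\text{ or }1\bmod L\}$. For some $\kappa>0$ we have $\partial_x\partial_yV=-\kappa$ if $y=x\pm e_1$, and $\partial_x\partial_yV=0$ for all other pairs with $x_1\ne y_1$.
\end{itemize}

\begin{thm}\label{thm:sparse}
Suppose {\rm({\bf V0})} and {\rm({\bf V2})}. There is $M_0$, depending only on $L$, $\kappa$ and $\sup_q\|V''(q)\|$, such that for $M\ge M_0$ the conclusions of Theorem~\ref{thm:full} hold for all Gibbs states at all $\beta>0$.
\end{thm}

The Riemann--Lebesgue lemma, together with approximation of densities in $L^1(\mu)$, gives return to equilibrium.

\begin{cor}
Under the hypotheses of either theorem, let $\mu'\ll\mu$ be a probability measure and let $f$ be bounded and measurable. Then
\[
\lim_{t\to\pm\infty}\int f\circ T_t\,d\mu'=\int\mu(f\,|\,\cT)\,d\mu'.
\]
In particular every pure phase is mixing, and a Gibbs state is ergodic in time if and only if it is a pure phase.
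\end{cor}

\begin{remarks}
\begin{enumerate}[1)]
\item The basic example is the nonlinear Klein--Gordon lattice
\begin{equation}\label{eq:KG}
V(q)=\sum_xW(q_x)+\frac\kappa2\sum_{\text{bonds }xy}(q_x-q_y)^2,
\end{equation}
with $W$ smooth and confining and $W'',W'''$ bounded. It satisfies the Hessian bound in ({\bf V1}) if $\sup W''+4\nu\kappa<4M-2$, and it has the structure required in ({\bf V2}). Multiple wells are allowed. We assume neither uniqueness of the Gibbs state nor any decay of spatial correlations.

\item The constant in \eqref{eq:main} does not depend on the support of $X$, so the bound also applies to extensive observables. For \eqref{eq:KG}, the energy current through a bond is a multiple of $(p_x+p_y)(q_x-q_y)$, and this has the form $\nabla^*X$. If $\sup_x\mu(q_x^2)<\infty$, the Green--Kubo integral of the total current in a box, divided by the volume, is therefore bounded uniformly in the box and in $\lambda$.

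\item We prove nothing about crystals without side chains, such as the Fermi--Pasta--Ulam--Tsingou chain. Condition ({\bf V0}) also excludes quartic potentials.
\end{enumerate}
\end{remarks}

The constant $4M-2$ in ({\bf V1}) cannot be increased.

\begin{example}
Let $\Gamma=\Z^\nu$ and $V=\frac a2\sum_xq_x^2$, with $a>\max\{0,4M-2\}$. The Gibbs state is a product measure, hence a pure phase. By continuity there is $r\in(0,1)$ with
\[
a=M\Omega^2-1-r^2,\qquad\text{where }\Omega=r+r^{-1}.
\]
By \eqref{eq:motion}, the observable $\ell=(i\Omega)^{-1}aq_x+p_x+\sum_{j\ge1}(ir)^ju_{x,j}$ satisfies $U_t\ell=e^{-i\Omega t}\ell$. Thus $|\ell|$ is a non-constant conserved quantity, and the flow is not ergodic.
\end{example}

\subsection{Positive Commutators for Liouville Operators}\label{ss:method}

For harmonic crystals the ergodic problem reduces to the spectral theory of the force matrix, see Lanford and Lebowitz \cite{LL} and van Hemmen \cite{vH}. The use of a harmonic lattice as a heat bath goes back to Rubin \cite{Ru} and to Ford, Kac and Mazur \cite{FKM}.

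The closest nonlinear result is that of Jak\v si\'c and Pillet \cite{JP}. They prove absolute continuity of the Liouville spectrum for a system with \emph{finitely} many degrees of freedom in a Gaussian reservoir that couples at almost all frequencies. Eckmann, Pillet and Rey-Bellet \cite{EPR} treat finite anharmonic chains between reservoirs that reduce to a Markov diffusion. Fidaleo and Liverani \cite{FL} treat a local anharmonic perturbation of a quantum crystal. For infinite anharmonic chains, Fritz, Funaki and Lebowitz \cite{FFL} classify stationary states after random exchanges have been added to the dynamics. We know of no published proof of mixing for a Hamiltonian lattice with infinitely many anharmonic interactions of a general form.

Our model differs from that of \cite{JP} in two ways. The nonlinear subsystem is infinite, so there is no compactness. Moreover the chains only carry frequencies in $[-2,2]$. The force they exert is analytic in time and is determined by its own past, so it supplies no fresh randomness.

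We proceed as follows. Let $Y$ be the Liouville vector field and $K$ its Jacobian. Covectors are transported by $\dot\xi=-K^T\xi$. If a quadratic form $G(\xi)$ increases under this transport, then $A=\nabla^*G\nabla$ satisfies
\[
B:=[Y,A]=\nabla^*\dot G\,\nabla\ \ge0 .
\]
We construct such a form explicitly, as a lattice version of a Morawetz functional \cite{Mor}. Monotone quadratic forms are a classical tool in hyperbolic dynamics \cite{Le,Wo}, and escape functions on the cotangent bundle were quantized for Anosov flows in \cite{FS}. Commutator methods with first order conjugate operators have been applied to parabolic flows, see \cite{Ti}.

The commutator $B$ is a Dirichlet operator, which in the Gaussian variables resembles a number operator. It is not bounded relative to $Y$. Mourre's method \cite{Mo} was extended to commutators of this kind in \cite{Sk,MS,GGM}, and to positive commutators without a gap in \cite{BKM}. Like these papers, we differentiate the regularized resolvent $(\lambda-Y+\eps B)^{-1}$ with respect to $\eps$.

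There is an obstacle: the second commutator $[B,A]$ has order three, so it is not dominated by $B$. We overcome it by estimating a full power of $B$ on the regularized resolvent, where positivity alone gives only $B^{1/2}$. A gain of this type was obtained for bound states in \cite{FMS}. Here it comes from a Bochner identity, as in \cite{BE}. First derivatives cost $\eps^{-1/2}$ and second derivatives cost $\eps^{-1}$. The term $\eps[B,A]$ therefore contributes $\eps^{-1/2}$, which is integrable. Second derivatives are measured in the Hilbert--Schmidt norm, so the estimate is independent of the dimension. This is what lets us treat an infinite crystal.

\section{Assumptions and Statement of the Resolvent Bound}\label{s:abstract}

In Sections~\ref{s:abstract}--\ref{s:proof}, $\mu=e^{-\Phi}dz$ is a probability measure on $\R^N$ with $\Phi$ smooth, and $Y$ is a smooth real vector field, also viewed as a differential operator. Inner products are antilinear in the first entry. We write
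\[
S=\Phi'',\qquad K_{kl}=\partial_lY_k,\qquad \nabla^*X=\nabla\Phi\cdot X-\operatorname{div}X .
\]
For a matrix function $E$ we put
\[
E(\xi)=\la\xi,E\xi\ra,\qquad E[f,h]=\int\la\nabla f,E\nabla h\ra\,d\mu,\qquad E[f]=E[f,f].
\]
For $Q\ge0$, the notation $E\prec Q$ means that $|\la\xi,E(z)\xi'\ra|^2\le Q(\xi)Q(\xi')$ for all $z,\xi,\xi'$. For a constant real symmetric matrix $Q$ we put
\[
A_Q=\nabla^*Q\nabla,\qquad \dot Q=-(KQ+QK^T).
\]
Thus $\dot Q(\xi)$ is the derivative of $Q(\xi)$ along $\dot\xi=-K^T\xi$.

\begin{cond}\label{c:flow}
The matrices $S$ and $K$ are bounded, $\operatorname{div}Y=0$ and $Y\Phi=0$.
\end{cond}

\begin{cond}\label{c:comm}
There are constant real symmetric matrices $G$, $b>0$ and $\rho>0$, a smooth real symmetric matrix function $g$, and constants $C_0\ge1$, $\theta\ge0$, with the following properties.
\begin{enumerate}[\quad\normalfont(1)]
\item $C_0^{-1}b\le g\le C_0b$, \ $b\le C_0\rho$, \ and $\dot G-g\prec\theta\rho$.
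\item For $Q\in\{b,\rho\}$ we have $\dot Q\prec C_0Q$ and $QSg\prec C_0Q$.
\item $GSg-gSG=E_1+E_2$, with continuous $E_1\prec C_0b$ and $E_2\prec\theta\rho$.
\item For $Q\in\{G,b,\rho\}$, all complex symmetric matrices $Z$ and all $\xi$,
\[
\Big|\sum_{i,k,l,m}Q_{ik}(\partial_kg_{lm})Z_{il}\,\xi_m\Big|
\le C_0\,\tr(\overline ZbZb)^{1/2}\,b(\xi)^{1/2}.
\]
\end{enumerate}
\end{cond}

The terms containing $\theta$ will come from cutting the side chains at a finite length, and $\rho$ will be a weight that grows along the chains. Put
\[
\|f\|_1^2=b[f],\qquad \|f\|_2^2=\int\tr(\overline{f''}\,b\,f''b)\,d\mu .
\]
For smooth $\varphi$ with $\varphi,\nabla\varphi\in L^2(\mu)$, let $\|\varphi\|_*\in[0,\infty]$ be the least constant such that
\[
|\la\varphi,f\ra|+|G[\varphi,f]|+|b[\varphi,f]|\le\|\varphi\|_*\|f\|_1,\qquad f\in C_c^\infty .
\]

Under Condition~\ref{c:flow} the flow of $Y$ is complete and preserves both $\mu$ and $C_c^\infty$. Hence $Y$ is essentially skew-adjoint on $C_c^\infty$. We denote its closure by $Y$ as well.

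\begin{thm}\label{thm:abstract}
Consider a sequence of systems, indexed by $J$ and of arbitrary dimensions, which satisfy Conditions~\ref{c:flow} and~\ref{c:comm} with a common $C_0$ and with $\theta_J\to0$. Let $\varphi_J$ be smooth functions with $\sup_J(\|\varphi_J\|+\rho_J[\varphi_J])<\infty$. Then for all $\Re\lambda>0$,
\[
\limsup_{J\to\infty}\big|\la\varphi_J,(\lambda-Y_J)^{-1}\varphi_J\ra\big|\le C\sup_J\|\varphi_J\|_*^2,
\]
where $C$ depends only on $C_0$.
\end{thm}

\section{Preliminaries}\label{s:prelim}

We fix one system satisfying Conditions~\ref{c:flow} and~\ref{c:comm}, and put $B=\nabla^*g\nabla$. In this section and the next, $c$ and $C$ denote positive constants depending only on $C_0$.

\subsection{Commutator Formulas}

Define
\[
R_Q(f,h)=\int\sum_{i,k,l,m}Q_{ik}(\partial_kg_{lm})\,\overline{\partial_i\partial_lf}\;\partial_mh\,d\mu .
\]
Condition~\ref{c:comm}~(4) gives
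\begin{equation}\label{eq:R}
|R_Q(f,h)|\le C_0\|f\|_2\|h\|_1,\qquad Q\in\{G,b,\rho\}.
\end{equation}

\begin{lemma}
Let $Q$ be constant, real and symmetric, and let $f,h\in C_c^\infty$. Then
\begin{align}
\la A_Qf,Yh\ra+\la Yf,A_Qh\ra&=-\dot Q[f,h],\label{eq:first}\\
\la A_Qf,Bh\ra&=\int\tr(\overline{f''}Qh''g)\,d\mu+R_Q(f,h)+(QSg)[f,h].\label{eq:bochner}
\end{align}
Formula \eqref{eq:bochner} holds for any smooth real symmetric $g$.
\end{lemma}

\begin{proof}
The left-hand side of \eqref{eq:first} is $Q[f,Yh]+Q[Yf,h]$. Insert $\nabla(Yh)=Y\nabla h+K^T\nabla h$, and likewise for $f$. The terms without $K$ add up to $\int Y\la\nabla f,Q\nabla h\ra\,d\mu=0$.

For \eqref{eq:bochner} we use $\partial_k\nabla^*X=\nabla^*\partial_kX+(SX)_k$ with $X=g\nabla h$. This yields
\[
Q[f,Bh]=\int\sum_{i,k,l,m}Q_{ik}\,\overline{\partial_l\partial_if}\;\partial_k(g_{lm}\partial_mh)\,d\mu+(QSg)[f,h],
\]
and the product rule completes the proof.
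\end{proof}

The trace term in \eqref{eq:bochner} is a Hermitian form in $f$ and $h$. It therefore drops out of the commutator:
\begin{equation}\label{eq:second}
\la A_Gf,Bh\ra-\la Bf,A_Gh\ra=R_G(f,h)-\overline{R_G(h,f)}+(E_1+E_2)[f,h].
\end{equation}

\begin{lemma}\label{lem:coercive}
For $Q\in\{b,\rho\}$, $0<\eps\le1$ and $f\in C_c^\infty$,
\[
\Re\la A_Qf,(\pm Y+\eps B)f\ra\ge c\,\eps\|f\|_2^2-C\,Q[f].
\]
\end{lemma}

\begin{proof}
By \eqref{eq:first}, $|\Re\la A_Qf,Yf\ra|\le C_0Q[f]$. Since $Q,g\ge C_0^{-1}b$, the trace term in \eqref{eq:bochner} with $h=f$ is at least $C_0^{-2}\|f\|_2^2$. The other two terms are bounded by $C_0\|f\|_2\|f\|_1+C_0Q[f]$. Finally $\|f\|_1^2\le C_0Q[f]$.
\end{proof}

\subsection{The Regularized Generator}

For $0\le\eps\le1$ let $L_\eps$ be the closure of $-Y+\eps B$ on $C_c^\infty$. Let $\cW\subseteq L^2(\mu)$ be the closure of $C_c^\infty$ in the Sobolev norm $\|f\|+\|f\|_1+\|f\|_2$.

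\begin{lemma}\label{lem:gen}
\begin{enumerate}[\quad\normalfont(1)]
\item $L_\eps$ is m-accretive, and $L_\eps^*$ is the closure of $Y+\eps B$ on $C_c^\infty$. For $\Re\lambda>0$, the operators $(\lambda+L_\eps)^{-1}$ and their adjoints are strongly continuous in $\eps\in[0,1]$.
\item Each $A_Q$ extends to a bounded operator from $\cW$ to $L^2(\mu)$. For $\eps>0$ the domains of $L_\eps$ and $L_\eps^*$, with their graph norms, embed continuously in $\cW$.
\end{enumerate}
\end{lemma}

The bounds in (2) may depend on the dimension. They are only used to justify passages to the limit.

\begin{proof}
(1) Let $s=\sup\|S\|$. On one half of the unit ball centred at any point $z$ we have $\Phi\le\Phi(z)+s/2$. The measure of this ball tends to zero as $|z|\to\infty$, so $\Phi(z)\to\infty$. Taylor's formula gives $|\nabla\Phi|^2\le2s(\Phi-\inf\Phi)$. Pick a real $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$, and put $\chi_n=\chi(\Phi/n)$. Then $\chi_n\in C_c^\infty$, $Y\chi_n=0$, $\chi_n\to1$ pointwise and $\nabla\chi_n\to0$ uniformly.

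The operators $\pm Y+\eps B$ are accretive on $C_c^\infty$. Let $\eps>0$, and let $h\in L^2(\mu)$ be orthogonal to $(1\mp Y+\eps B)C_c^\infty$. We may take $h$ real. It solves $(1\pm Y+\eps B)h=0$ and is smooth by ellipticity. Testing with $\chi_n^2h$ gives
\[
\|\chi_nh\|^2+\eps\,g[\chi_nh]=\eps\int h^2g(\nabla\chi_n)\,d\mu\longrightarrow0,
\]
so $h=0$. Both closures are thus m-accretive, and this is also true for $\eps=0$. Each is contained in the adjoint of the other, so they are mutually adjoint by maximality. Strong continuity follows because $C_c^\infty$ is a common core, on which the operators depend continuously on $\eps$, and the resolvents have norm at most $1/\Re\lambda$.

(2) The first claim follows from \eqref{eq:bochner} with $g$ replaced by $Q$. For the second, $\eps g[f]=\Re\la f,L_\eps f\ra$ controls $\|f\|_1$. Lemma~\ref{lem:coercive} gives $c\,\eps\|f\|_2^2\le C\|f\|_1^2+\|A_bf\|\|L_\eps f\|$, which controls $\|f\|_2$ by the first claim. The same argument applies to $L_\eps^*$.
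\end{proof}

\section{Proof of the Abstract Result}\label{s:proof}

We state three estimates for a single system, deduce Theorem~\ref{thm:abstract} from them, and then prove them. Assume $\|\varphi\|_*\le1$ and $\Re\lambda>0$. Put
\[
\psi=(\lambda+L_\eps)^{-1}\varphi,\qquad \tpsi=(\bar\lambda+L_\eps^*)^{-1}\varphi,\qquad
F(\eps,\lambda)=\la\varphi,\psi\ra=\la\tpsi,\varphi\ra .
\]
The function $F$ is continuous in $\eps\in[0,1]$, and
\begin{equation}\label{eq:trivial}
|F|\le\|\varphi\|^2/\Re\lambda .
\end{equation}
In the three propositions $0<\eps\le1$.

\begin{prop}\label{p:reg}
We have $\eps\|\psi\|_1^2\le C|F|$ and $\eps^2\|\psi\|_2^2\le C(1+|F|)$. The same bounds hold for $\tpsi$.
\end{prop}

\begin{prop}\label{p:weight}
There is $\lambda_0$, depending only on $C_0$, such that $\rho[\psi]\le\rho[\varphi]$ and $\rho[\tpsi]\le\rho[\varphi]$ whenever $\Re\lambda\ge\lambda_0$.
\end{prop}

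\begin{prop}\label{p:diff}
The function $F$ is $C^1$ in $\eps\in(0,1]$, and $\partial_\eps F=I+\cE$. Here $I$ and $\cE$ are continuous in $\eps$, and
\[
|I|\le C\eps^{-1/2}(1+|F|),\qquad \cE=(\dot G-g+\eps E_2)[\tpsi,\psi].
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
By homogeneity we may assume $\|\varphi_J\|_*\le1$ for all $J$. At $\eps=1$, Proposition~\ref{p:reg} gives $|F_J|\le\|\psi\|_1\le C|F_J|^{1/2}$. Hence $|F_J(1,\lambda)|\le C$. For $\eps\in[0,1]$ define
\begin{equation}\label{eq:Delta}
\Delta_J(\eps,\lambda)=\int_\eps^1\cE_J(s,\lambda)\,ds
=F_J(1,\lambda)-F_J(\eps,\lambda)-\int_\eps^1I_J(s,\lambda)\,ds .
\end{equation}
At $\eps=0$ the first integral is improper, and the right-hand side shows that it converges.

By \eqref{eq:trivial} and Proposition~\ref{p:diff}, $|\Delta_J|\le C(1+\|\varphi_J\|^2/\Re\lambda)$. The vectors $\psi$ and $\tpsi$ are holomorphic and antiholomorphic in $\lambda$, respectively, with values in $\cW$. Hence $\Delta_J(\eps,\cdot)$ is holomorphic for $\eps>0$, and by the preceding bound also for $\eps=0$. For $\Re\lambda\ge\lambda_0$, Proposition~\ref{p:weight} gives
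\[
|\Delta_J(\eps,\lambda)|\le2\theta_J\,\rho_J[\varphi_J]\longrightarrow0 .
\]
By Vitali's theorem, $\Delta_J(\eps,\lambda)\to0$ for every $\eps\in[0,1]$ and every $\Re\lambda>0$.

Fix $\lambda$ and put $\gamma(\eps)=\limsup_J|F_J(\eps,\lambda)|$. This is a bounded measurable function. By \eqref{eq:Delta}, \eqref{eq:trivial} and Fatou's lemma,
\[
\gamma(\eps)\le C+C\int_\eps^1s^{-1/2}(1+\gamma(s))\,ds,\qquad 0\le\eps\le1 .
\]
Gronwall's inequality gives $\gamma(0)\le C$.
\end{proof}

\begin{proof}[Proof of Propositions~\ref{p:reg} and~\ref{p:weight}]
We treat $\psi$. For $\tpsi$, replace $Y$ by $-Y$ and $\lambda$ by $\bar\lambda$. The first bound follows from
\[
\Re F=\Re\lambda\,\|\psi\|^2+\eps\,g[\psi].
\]
By Lemma~\ref{lem:gen}~(2), Lemma~\ref{lem:coercive} extends to $f=\psi$, and so does the identity $\la A_Qf,\varphi\ra=Q[f,\varphi]$. For $Q\in\{b,\rho\}$ we obtain
\[
\Re\lambda\;Q[\psi]+c\,\eps\|\psi\|_2^2\le C\,Q[\psi]+|Q[\psi,\varphi]| .
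\]
For $Q=b$ the right-hand side is at most $C\|\psi\|_1^2+\|\psi\|_1\le C(1+\eps^{-1}|F|)$. This proves Proposition~\ref{p:reg}. For $Q=\rho$ we get $(\Re\lambda-C)\rho[\psi]\le\rho[\psi]^{1/2}\rho[\varphi]^{1/2}$, which proves Proposition~\ref{p:weight}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:diff}]
As functions of $\eps\in(0,1]$, the vectors $\psi$ and $\tpsi$ are continuous in $L^2(\mu)$ and, by Proposition~\ref{p:reg}, locally bounded in $\cW$. Since $\|f\|_1^2\le\|f\|\|A_bf\|$ on $\cW$, they are continuous for $\|\cdot\|_1$. In particular $\cE$ is continuous.

The identity $\la f,L_{\eps'}h\ra-\la L_\eps^*f,h\ra=(\eps'-\eps)g[f,h]$ extends from $C_c^\infty$ to $f=\tpsi_\eps$ and $h=\psi_{\eps'}$. It then reads
\[
F(\eps)-F(\eps')=(\eps'-\eps)\,g[\tpsi_\eps,\psi_{\eps'}].
\]
Hence $F$ is $C^1$, and $\partial_\eps F=-g[\tpsi,\psi]$.

By \eqref{eq:first} and \eqref{eq:second}, for $f,h\in C_c^\infty$,
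\begin{multline*}
\la A_Gf,(\lambda+L_\eps)h\ra-\la(\bar\lambda+L_\eps^*)f,A_Gh\ra\\
=\dot G[f,h]+\eps\big(R_G(f,h)-\overline{R_G(h,f)}+(E_1+E_2)[f,h]\big).
\end{multline*}
Every term is continuous in the graph norms, so we may take $f=\tpsi$ and $h=\psi$. The left-hand side becomes $G[\tpsi,\varphi]-G[\varphi,\psi]$. Therefore $\partial_\eps F=I+\cE$ with
\[
I=G[\varphi,\psi]-G[\tpsi,\varphi]+\eps\big(R_G(\tpsi,\psi)-\overline{R_G(\psi,\tpsi)}+E_1[\tpsi,\psi]\big).
\]
Using \eqref{eq:R} and $\|\varphi\|_*\le1$, we get
\[
|I|\le\|\psi\|_1+\|\tpsi\|_1+C_0\eps\big(\|\tpsi\|_2\|\psi\|_1+\|\psi\|_2\|\tpsi\|_1+\|\tpsi\|_1\|\psi\|_1\big).
\]
By Proposition~\ref{p:reg} this is at most $C\eps^{-1/2}(1+|F|)$.
\end{proof}

\section{Application to the Crystal}\label{s:crystal}

We return to the setting of Subsection~\ref{ss:model} and assume ({\bf V0}).

\subsection{Finite Subsystems}

Let $\Lambda=\{-nL,\dots,nL-1\}^\nu$ with $n\in\N$, where $L=1$ in the case ({\bf V1}). Let $J\ge12$. The \emph{interior} coordinates are those with $x\in\Lambda$ and depth at most $J$. Define $Y^{\Lambda,J}$ by freezing all other coordinates, and by deleting $u_{x,J+1}$ from the equation for $u_{x,J}$ in \eqref{eq:motion}.

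Given the exterior coordinates, the interior ones have law $e^{-\Phi}dz$, where
\[
\Phi=\beta\Big(V_\Lambda(q)+\frac{|p|^2}{2M}+\frac12\sum_{j=1}^J|u_j|^2\Big)+\text{const}
\]
and $V_\Lambda$ is the sum of those $V_x$ that depend on interior coordinates. This law depends on the exterior only through $q|_{\Lambda^c}$. The field $Y^{\Lambda,J}$ is divergence free, and $Y^{\Lambda,J}\Phi=0$ because the sum telescopes. So Condition~\ref{c:flow} holds, with
\[
S=\beta\operatorname{diag}(V'',M^{-1},1,\dots,1).
\]
From now on $V''$ denotes the $\Lambda\times\Lambda$ block of the Hessian. Constants in this section do not depend on $\Lambda$, $J$ or the exterior coordinates.

\begin{lemma}\label{lem:dyn}
The flow $T_t$ preserves $\mu$. The unitary groups $U_t^{\Lambda,J}$ generated by $Y^{\Lambda,J}$ converge strongly to $U_t$ on $L^2(\mu)$ as $n,J\to\infty$. Moreover $U_t$ fixes $L^2(\cT,\mu)$ pointwise.
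\end{lemma}

\begin{proof}
The fields $Y^{\Lambda,J}$ are uniformly Lipschitz on $\cX$ and converge pointwise to the field in \eqref{eq:motion}. By Gronwall's inequality their flows converge pointwise to $T_t$. Each of these flows preserves the conditional laws above, hence $\mu$. Dominated convergence for bounded continuous functions, which are dense in $L^2(\mu)$, gives the first two claims. The last claim holds for every $U_t^{\Lambda,J}$ and passes to the limit.
\end{proof}

\subsection{The Positive Commutator}

Write a covector as $\xi=(\eta,w,v_1,\dots,v_J)$, with components dual to $(q,p,u_1,\dots,u_J)$. Here $\eta,w\in\R^\Lambda$ and $v_j\in\R^{\Lambda\cap\Gamma}\subseteq\R^\Lambda$. Let $\chi$ be the indicator function of $\Gamma$. Put $v_0=\chi w$, and $v_j=0$ for $j>J$. The equation $\dot\xi=-K^T\xi$ becomes
\begin{equation}\label{eq:cot}
\dot\eta=V''w,\qquad M\dot w=v_1-\eta,\qquad \dot v_j=v_{j+1}-v_{j-1}\quad(1\le j\le J).
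\end{equation}
We abbreviate
\[
y=\dot v_0=M^{-1}(v_1-\chi\eta),\qquad s_j=v_{j-1}+v_{j+1}\quad(j\ge1),
\]
and define
\[
b(\xi)=|\eta|^2+|w|^2+|v_1|^2+\sum_{j\ge1}|s_j|^2,\qquad
\rho(\xi)=|\eta|^2+|w|^2+\sum_{j\ge1}2^j|v_j|^2 .
\]
Since $v_{j+1}=s_j-v_{j-1}$, we have
\begin{equation}\label{eq:near}
|v_j|^2\le C_j\,b(\xi)\qquad\text{for each }j .
\end{equation}
In particular $b>0$. For $0<m<M$ let
\[
G_m(\xi)=M\la v_0,y\ra-\sum_{j\ge1}(2j-1)\la v_j,v_{j+1}\ra-4m\sum_{j\ge0}\la v_j,v_{j+1}\ra .
\]

\begin{lemma}\label{lem:virial}
We have $\dot G_m(\xi)=g_m(\xi)-(2J-1+4m)|v_J|^2$, where
\[
g_m(\xi)=(4m-2)|v_0|^2-\la v_0,V''w\ra+(M-m)|y|^2+m|2v_1-y|^2+\sum_{j\ge1}|s_j|^2 .
\]
\end{lemma}

\begin{proof}
Put $d_j=|v_j|^2+\la v_{j-1},v_{j+1}\ra$, so that $d_J=|v_J|^2$. By \eqref{eq:cot}, $\frac d{dt}\la v_j,v_{j+1}\ra=d_{j+1}-d_j$ for $1\le j<J$. Expanding the squares gives $\sum_{j\ge1}|s_j|^2=2\sum_{j=1}^Jd_j+|v_0|^2-|v_1|^2$. Summing by parts, we find
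\begin{align*}
-\frac d{dt}\sum_{j\ge1}(2j-1)\la v_j,v_{j+1}\ra&=2\sum_{j=1}^Jd_j-d_1-(2J-1)d_J\\
&=\sum_{j\ge1}|s_j|^2-|v_0|^2-\la v_0,v_2\ra-(2J-1)|v_J|^2 .
\end{align*}
The other two terms satisfy
\begin{align*}
\frac d{dt}\,M\la v_0,y\ra&=M|y|^2+\la v_0,v_2\ra-|v_0|^2-\la v_0,V''w\ra,\\
\frac d{dt}\sum_{j\ge0}\la v_j,v_{j+1}\ra&=\la y,v_1\ra-|v_0|^2-|v_1|^2+|v_J|^2 .
\end{align*}
Multiply the last identity by $-4m$, add the three, and complete the square.
\end{proof}

\begin{prop}\label{p:positive}
Suppose {\rm({\bf V1})}, or suppose {\rm({\bf V2})} and $M\ge M_0$. There are $m\in(0,M)$ and a matrix $N_1$ with $\|N_1\|\le C$ such that the forms
\[
G(\xi)=G_m(\xi)+\la\eta,N_1w\ra,\qquad g(\xi)=\dot G(\xi)+(2J-1+4m)|v_J|^2
\]
satisfy $c\,b\le g\le C\,b$.
\end{prop}

\begin{proof}
The upper bound follows from Lemma~\ref{lem:virial} and \eqref{eq:cot}. We prove the lower bound.

\medskip\noindent{\bf Case (V1).} Here $v_0=w$. We may assume $\delta<M$. Take $N_1=0$ and $m=M-\delta/8$. Then
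\[
g(\xi)\ge\frac\delta2|w|^2+\frac\delta8|y|^2+m|2v_1-y|^2+\sum_{j\ge1}|s_j|^2 .
\]
The right-hand side controls $v_1$, and hence $\eta=v_1-My$.

\medskip\noindent{\bf Case (V2), Step I.} Let $a=\sup\|V''\|$, $M\ge4$ and $m=M/2$. Put
\[
\Xi=M\big(|v_0|^2+|y|^2+|v_1|^2\big).
\]
We have $|y|^2+|2v_1-y|^2\ge\frac12(|y|^2+|v_1|^2)$ and $|\la v_0,V''w\ra|\le M|v_0|^2+a^2|w|^2/(4M)$. Therefore
\begin{equation}\label{eq:contact}
g_m(\xi)\ge\frac\Xi4+\sum_{j\ge1}|s_j|^2-\frac{a^2}{4M}|w|^2 .
\end{equation}

\medskip\noindent{\bf Step II.} We spread this positivity to the layers without chains, using a hierarchy of weights of the kind familiar from hypocoercivity \cite{Vi}. In this step the constants depend only on $L,\kappa,a$, and not on $M$.

Put $\vartheta=-M^{-1/2}\eta$, and let a prime denote $M^{1/2}\,d/dt$. Then
\[
w'=\vartheta+M^{-1/2}v_1,\qquad \vartheta'=-V''w,\qquad |\chi w|^2+|\chi\vartheta|^2\le2\Xi .
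\]
For $0\le l\le L$, let $w_l$ be the vector with entries $w(x+le_1)$, indexed by the $x\in\Lambda$ with $x_1\equiv0\bmod L$. Entries outside $\Lambda$ are taken to be zero. Define $\vartheta_l$ in the same way. By ({\bf V2}),
\[
w_l'=\vartheta_l\quad(2\le l<L),\qquad
\vartheta_l'=\kappa(w_{l+1}+w_{l-1})-W_lw_l\quad(1\le l<L),
\]
where $\|W_l\|\le a$. Put $d=2(L-2)$ and
\[
(\zeta_0,\zeta_1,\dots,\zeta_d,\zeta_{d+1})=(\vartheta_1,w_2,\vartheta_2,\dots,w_{L-1},\vartheta_{L-1},w_L).
\]
The vectors $w_0,w_1,\zeta_0,\zeta_{d+1}$ involve only sites of $\Gamma$, so they are $O(\Xi^{1/2})$. Hence for $0\le k\le d$,
\[
\zeta_k'=c_k\zeta_{k+1}+r_k,\qquad c_k\in\{1,\kappa\},\qquad
|r_k|\le C\Big(\Xi^{1/2}+\sum_{1\le i<k}|\zeta_i|\Big).
\]

Let $0<\tau<1$, $\alpha_k=\tau^{1-2^{-k}}$ and $P=\sum_{k=1}^d\alpha_k\la\zeta_{k-1},\zeta_k\ra$. Then
\[
P'=\sum_{k=1}^d\alpha_kc_{k-1}|\zeta_k|^2
+\sum_{k=1}^d\alpha_k\big(\la r_{k-1},\zeta_k\ra+\la\zeta_{k-1},c_k\zeta_{k+1}+r_k\ra\big).
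\]
The second sum is bounded by $C\,\Xi^{1/2}(\Xi^{1/2}+\sum_{i=1}^d|\zeta_i|)$ plus finitely many terms $C\alpha_k|\zeta_i||\zeta_j|$, where $1\le i\le k-1$ and $1\le j\le\min\{k+1,d\}$. For such indices
\[
\frac{\alpha_k}{(\alpha_i\alpha_j)^{1/2}}\le\frac{\alpha_k}{(\alpha_{k-1}\alpha_{k+1})^{1/2}}=\tau^{2^{-k-2}} .
\]
If $\tau$ is small, these terms are absorbed by the first sum, and we get $P'\ge c\sum_{k=1}^d|\zeta_k|^2-C\,\Xi$. Also $|w|^2+|\vartheta|^2\le\sum_{k=1}^d|\zeta_k|^2+2\Xi$. After multiplying $P$ by a constant we therefore have
\begin{equation}\label{eq:ladder}
P'\ge|w|^2+|\vartheta|^2-C_1\Xi .
\end{equation}

\medskip\noindent{\bf Step III.} Every term of $P$ pairs a component of $\eta$ with a component of $w$. So we can define $N_1$ by $\la\eta,N_1w\ra=M^{1/2}P/(8C_1)$. Let $M\ge M_0:=\max\{4,4C_1a^2\}$. By \eqref{eq:contact} and \eqref{eq:ladder},
\[
g(\xi)=g_m(\xi)+\frac{P'}{8C_1}\ge\frac\Xi8+\sum_{j\ge1}|s_j|^2+\frac{|w|^2+M^{-1}|\eta|^2}{16C_1}\ge c\,b(\xi).\qedhere
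\]
\end{proof}

\subsection{Checking the Abstract Assumptions}

We verify Condition~\ref{c:comm} for these $G,g,b,\rho$, with a fixed $C_0$ and with $\theta=CJ2^{-J}$. Decompose all matrices into blocks according to depth. The matrices $K,S,b,g$ are uniformly bounded, and they connect depths differing by at most two. The matrix $G$ connects depths differing by at most one, and its blocks at depth $j$ have norm $O(1+j)$.

\medskip\noindent\emph{Condition~\ref{c:comm}~(1).} This follows from Proposition~\ref{p:positive} and the bounds $|v_J|^2\le2^{-J}\rho(\xi)$ and $b\le C\le C\rho$.

\medskip\noindent\emph{Condition~\ref{c:comm}~(2).} The form $b$ is the sum of the squares of $\eta,w,v_1,s_1,\dots,s_{J+1}$. The derivatives of $\eta$ and $w$ are given in \eqref{eq:cot}. With $s_0:=2v_1-y$, the others are
\begin{gather*}
\dot v_1=s_1-2v_0,\qquad \dot s_j=s_{j+1}-s_{j-1}\quad(1\le j<J),\\
\dot s_J=2s_{J+1}-s_{J-1},\qquad \dot s_{J+1}=-s_J .
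\end{gather*}
Hence $b(\dot\xi)\le C\,b(\xi)$, and $\dot b\prec Cb$. Since $0\le g\le Cb\le C$, we have $|b\xi|^2+|g\xi|^2\le C\,b(\xi)$. This gives $bSg\prec Cb$. By the band structure, $\rho^{1/2}K^T\rho^{-1/2}$ and $\rho^{1/2}Sg\rho^{-1/2}$ are uniformly bounded. This gives both bounds for $Q=\rho$.

\medskip\noindent\emph{Condition~\ref{c:comm}~(3).} On two-sided sequences $(v_j)_{j\in\Z}$, let $(\sigma_\pm v)_j=v_{j+1}\pm v_{j-1}$, and let $\mathsf x$ be multiplication by $j-1$. Between depths in $[2,J]$, the blocks of $S$, $g$ and $G$ agree with those of $\beta$, $\sigma_+^2$ and
\[
G_\infty=-\tfrac12(\mathsf x\sigma_++\sigma_+\mathsf x)-2m\sigma_+ ,
\]
respectively. From $[\mathsf x,\sigma_+]=-\sigma_-$ and $[\sigma_+,\sigma_-]=0$ we get $[G_\infty,\sigma_+^2]=2\sigma_+\sigma_-\sigma_+$. Extend $v=(v_0,\dots,v_J)$ by zero to $\Z$, and do the same for a second covector $\tilde\xi$. Then
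\[
\la\xi,(GSg-gSG)\tilde\xi\ra=2\beta\la\sigma_+v,\sigma_-\sigma_+\tilde v\ra+\la\xi,E_0\tilde\xi\ra+\la\xi,E_2\tilde\xi\ra .
\]
Here $E_0$ involves only depths at most $6$ and has norm $O(1)$. The matrix $E_2$ involves only depths at least $J-4$ and has norm $O(J)$. Since
\[
\|\sigma_+v\|^2=|v_0|^2+|v_1|^2+\sum_{j\ge1}|s_j|^2\le b(\xi),
\]
the first term is $\prec4\beta b$. By \eqref{eq:near} we have $E_0\prec Cb$, and we let $E_1$ be the sum of these two terms. Finally $E_2\prec CJ2^{-J}\rho$.

\medskip\noindent\emph{Condition~\ref{c:comm}~(4).} The form $G$ depends on $\eta$ only through the term $\la\eta,N_0w\ra$, where $N_0=N_1-\chi$. By \eqref{eq:cot}, $g(\xi)$ is therefore a constant form plus $\la N_0w,V''(q)w\ra$. Consequently $\partial_kg_{lm}$ vanishes unless $k$ is an $\eta$-index and $l,m$ are $w$-indices. The tensor $V'''$ is bounded and of finite range. By the Cauchy--Schwarz inequality,
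\[
\Big|\sum_{x,x',x''}V'''_{xx'x''}\,\Theta_{xx'}\,w_{x''}\Big|\le C\|\Theta\|_{\rm HS}\,|w|
\]
for every matrix $\Theta$. So the sum in Condition~\ref{c:comm}~(4) is at most $C\|(QZ)^{\eta w}\|_{\rm HS}\,|w|$, where the superscripts indicate the block.

For $Q=b$ and $Q=\rho$ this block is $Z^{\eta w}$. For $Q=G$ it is $\frac12N_0Z^{ww}$. Let $\Pi$ be the projection onto $(\eta,w)$. Since $\Pi\le b$, we have $\|\Pi Z\Pi\|_{\rm HS}^2\le\tr(\overline ZbZb)$. The required bound follows.

\subsection{Proof of Theorems~\ref{thm:full} and~\ref{thm:sparse}}

\noindent{\bf Step I: the bound \eqref{eq:main}.}
Take $\Lambda$ and $J\ge k+2$ so large that $X$ and $\varphi$ involve only interior coordinates. Fix the exterior coordinates, and let $\|\cdot\|_{\rm ext}$ be the $L^2$ norm for the conditional law. For almost every exterior configuration, the conditional norms of $X,\varphi,\nabla\varphi$ and the quantity $\rho[\varphi]$ are finite. They do not depend on $J$.

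For $f\in C_c^\infty$ we have $\la\varphi,f\ra=\la X,\nabla f\ra$. The vector fields $X$, $G\nabla\varphi$ and $b\nabla\varphi$ have components only at depths at most $k+2$. By \eqref{eq:near},
\[
\|\varphi\|_*^2\le C_k\big(\|X\|_{\rm ext}^2+\|\nabla\varphi\|_{\rm ext}^2\big).
\]
Apply Theorem~\ref{thm:abstract} as $J\to\infty$, with $\Lambda$ and $q|_{\Lambda^c}$ fixed. Then integrate over the exterior, using \eqref{eq:trivial} and Fatou's lemma. The result is
\[
\limsup_{J\to\infty}\Big|\int_0^\infty e^{-\lambda t}\la\varphi,U_t^{\Lambda,J}\varphi\ra\,dt\Big|
\le C_k\big(\|X\|^2+\|\nabla\varphi\|^2\big).
\]
The constant does not depend on $\Lambda$, so Lemma~\ref{lem:dyn} gives \eqref{eq:main}.

The real part of the Laplace transform in \eqref{eq:main} is $\pi$ times the Poisson integral of the spectral measure of $\varphi$. This measure therefore has a bounded density.

\medskip\noindent{\bf Step II: the singular subspace.}
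Let $f$ belong to the singular spectral subspace of $U_t$. By Step I it is orthogonal to all $\varphi$ as above.

Fix a finite set $D$ of coordinates, an index $i\in D$ and $h\in C_c^\infty(\R^D)$. Let $X$ have the single component $X_i=hh_1$. Here $h_1$ is a smooth compactly supported function of a finite set of coordinates outside $D$, and this set includes all coordinates outside $D$ on which $\partial_iH$ depends. Then $X$, $\nabla^*X$ and $\nabla\nabla^*X$ are bounded. Varying $h_1$, we conclude that for almost every configuration outside $D$,
\[
\int_{\R^D}f\;\partial_i\big(he^{-\Phi_D}\big)\,dz_D=0,
\]
where $e^{-\Phi_D}$ is the conditional density.

Let $h$ run through a countable dense family of test functions. It follows that, almost surely, $f$ has zero distributional gradient in the variables $D$. So $f$ is measurable with respect to the coordinates outside $D$. Since $D$ was arbitrary, $f\in L^2(\cT,\mu)$. Together with Lemma~\ref{lem:dyn}, this shows that the absolutely continuous subspace is exactly $L^2(\cT,\mu)^\perp$.

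\medskip\noindent{\bf Step III: multiplicity.}
Fix $x\in\Gamma$. For $h\in\ell^2(\N)$ let $\ell(h)=\sum_{j\ge1}h_ju_{x,j}$, so that $\|\ell(h)\|^2=\beta^{-1}\|h\|^2$. Let $\sigma$ be the skew-adjoint operator $(\sigma h)_j=h_{j+1}-h_{j-1}$, where $h_0=0$. By \eqref{eq:motion}, the generator of $U_t$ maps $\ell(h)$ to $-\ell(\sigma h)-h_1p_x/M$. This holds for finitely supported $h$, and by closure for all $h$. Hence
\[
\frac d{dt}\,U_t\,\ell(e^{t\sigma}h)=-M^{-1}(e^{t\sigma}h)_1\,U_tp_x .
\]

In the representation $h_j=i^j\int_0^\pi\hat h(s)\sin(js)\,ds$, the operator $\sigma$ is multiplication by $2i\cos s$. If $\hat h\in C_c^\infty((0,\pi))$, then $(e^{t\sigma}h)_1$ decays faster than any power of $t$. By density, the limit
\[
\ell_+(h)=\lim_{t\to\infty}U_t\,\ell(e^{t\sigma}h)
\]
exists in $L^2(\mu)$ for all $h$. The $\ell_+(h)$ with $h$ real form a centred Gaussian family with the same covariance as the $\ell(h)$, and $U_t\ell_+(h)=\ell_+(e^{-t\sigma}h)$.

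On the $n$-th Wiener chaos of this family, $U_t$ acts as the $n$-th symmetric tensor power of $e^{-t\sigma}$. Its maximal spectral type there is Lebesgue measure on $[-2n,2n]$. These subspaces are mutually orthogonal, so almost every real frequency has infinite multiplicity. Since $L^2(\mu)$ is separable, the spectrum on $L^2(\cT,\mu)^\perp$ is countable Lebesgue. \qed

\end{document}
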